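\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Po}{\mathbb{P}^1}
\newcommand{\zm}{\mathbb{Z}/m}
\newcommand{\mg}{\mathcal{M}_g}
\newcommand{\ag}{\mathcal{A}_g}
\newcommand{\gra}{(G,r,\underline{a})}
\newcommand{\mgra}{\mathcal{M}(G,r,\underline{a})}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\wt}[1]{\lVert #1\rVert}
\DeclareMathOperator{\Spec}{Spec}
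\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Def}{Def}

\begin{document}

\title[Murphy's law for Ekedahl--Oort strata of curves]{Murphy's law for the Ekedahl--Oort stratification of the moduli space of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be an odd prime. We prove that every singularity of finite type over $\overline{\F}_p$, reduced or not, occurs up to a smooth factor on an Ekedahl--Oort stratum, and on an $a$-number stratum, of the moduli space of smooth curves of some genus. The curves involved are tame abelian covers of $\Po$. We also prove that every reduced singularity occurs on a Newton stratum, and on a $p$-rank stratum, of a Hurwitz space of such covers. This contrasts with the theorems of Bouw, Lin--Mantovan--Singhal and Blache, by which the open stratum of the Hurwitz space is the one predicted by the ambient Shimura variety. The key step is the construction of covers whose Galois action extends to every deformation of constant $a$-number.
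\end{abstract}

\maketitle

\section{Introduction}

The arithmetic Schottky problem in characteristic $p$ asks how the Torelli locus meets the strata of $\ag$ defined by the $p$-rank, the $a$-number, the Ekedahl--Oort type and the Newton polygon. We study the geometry of these intersections by means of abelian covers of $\Po$. All moduli spaces are taken over $k=\overline{\F}_p$.

Let $G$ be an abelian group of order prime to $p$, and let $\mgra$ be the Hurwitz space of $G$-covers of $\Po$ with $r$ branch points and inertia type $\underline a$. Its image in $\ag$ lies in a Shimura variety of PEL type. Bouw \cite{Bouw} proved that for large $p$ the generic cover has the largest $p$-rank that this Shimura variety allows. Lin, Mantovan and Singhal \cite{LMS} proved that it is $\mu$-ordinary when $r\le 5$ and $p$ is large, and Blache \cite{Blache} removed both restrictions. So the open stratum of $\mgra$ is understood. We are concerned with the other strata, and with the strata of $\mg$ that contain them.

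On $\ag$ the Ekedahl--Oort strata are smooth and equidimensional \cite{Oort,VW}, and on PEL Shimura varieties with good reduction the Newton strata are equidimensional \cite{Hamacher}. Some of this regularity persists for curves. The $p$-rank strata of $\mg$ are pure of the expected dimension \cite[Theorem 2.3]{FvdG}, and so are those of the hyperelliptic locus \cite{GP}. For the finer stratifications there are results in small genus or small codimension \cite{Pries,Zhou}, dimension bounds \cite{Drag}, existence results for covers that are not $\mu$-ordinary \cite{LMS2}, and constraints on supersingular families when $g$ is fixed and $p$ varies \cite{UY}. One would like a structure theory for these strata, valid in every genus. We show that for odd $p$ no local property of Ekedahl--Oort strata of $\mg$ can hold in general, beyond those that all schemes of finite type acquire after multiplication by an affine space.

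For an Ekedahl--Oort type $w$, let $\mg^w=\mg\times_{\ag}\ag^w$ be the scheme-theoretic preimage of the smooth stratum $\ag^w$. Let $\mg^{(\alpha)}$ be the locus of curves of $a$-number $\alpha$, with its determinantal scheme structure (see Section \ref{strata}).

\begin{theorem}\label{main}
Let $p$ be an odd prime, and let $X$ be a non-empty affine scheme of finite type over $k$. There exist an abelian monodromy datum $\gra$ with $G$ of exponent $p+1$, an open subscheme $U\subseteq X\times\A^N$ surjecting onto $X$, and a morphism $U\to\mgra$ with the following properties. Write $g$ for the genus of the covers.
\begin{enumerate}[leftmargin=*]
\item There is an Ekedahl--Oort type $w$, of $a$-number $\alpha$, such that $U\to\mg$ induces \'etale morphisms $U\to\mg^w$ and $U\to\mg^{(\alpha)}$.
\item The scheme $U_{\rm red}$ is \'etale over a Newton stratum and over a $p$-rank stratum of $\mgra$, both taken with their reduced structure.
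\end{enumerate}
\end{theorem}

Following Vakil \cite{Vakil}, a \emph{singularity type} is a class of pointed schemes for the equivalence relation generated by smooth pointed morphisms. In his terminology, Theorem \ref{main} is an instance of Murphy's law.

\begin{corollary}\label{murphy}
Let $p$ be odd. Every singularity type of finite type over $k$ occurs on an Ekedahl--Oort stratum, and on an $a$-number stratum, of some $\mg$. Every reduced one occurs on a Newton stratum, and on a $p$-rank stratum, of some $\mgra$.
\end{corollary}

For example, the Torelli locus can meet an Ekedahl--Oort stratum with any prescribed multiplicity, and the $p$-rank strata of Hurwitz spaces need not be equidimensional (Remark \ref{examples}).

Part (1) of Theorem \ref{main} concerns all curves of genus $g$, not only those with an action of $G$. The passage from the Hurwitz space to $\mg$ rests on the following rigidity statement.

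\begin{theorem}\label{rigid}
Let $p$ be odd. For every sufficiently large even $r$ there is an abelian monodromy datum $\gra$, with $G$ of exponent $p+1$, such that the following holds. If $C$ is any cover with this datum, of genus $g$ and $a$-number $\alpha$, then the action of $G$ extends to the universal deformation of $C$ in $\mg^{(\alpha)}$. The data used in Theorem \ref{main} also have this property.
\end{theorem}

Our results have the following limits. We do not treat $p=2$, or the Newton strata of $\mg$ itself. The genus in Theorem \ref{main} is very large, and we do not determine which types occur in a given genus. See Remark \ref{limits}.

The proof goes as follows. We first present $X$, up to a smooth factor, as a space of configurations of points on $\Po$ in which certain quadruples are required to be harmonic. This is a variant of the universality theorem of Mn\"ev \cite{Mnev}, in the scheme-theoretic form of \cite{Lafforgue,LV}, and it uses von Staudt's constructions. Each harmonic condition is then expressed as the degeneration of one block of the Hasse--Witt matrix. The idea of reading relations among branch points from generalized Hasse--Witt invariants is due to Tamagawa \cite{Tamagawa}.

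Two difficulties remain. First, the characters that detect the quadruples generate a large group, and its other members could impose unwanted conditions. We add generic branch points that leave the detecting blocks unchanged, and use the Gauss--Manin connection to show that they make the unwanted factors $\mu$-ordinary. Second, a deformation inside $\mg^w$ has no evident reason to preserve the Galois action. We enlarge $G$, by a random construction borrowed from coding theory, until products of exact differentials span all non-invariant quadratic differentials.

In Section \ref{pre} we fix notation. Section \ref{harmonic} treats harmonic configurations. In Section \ref{factors} we study single isotypic factors of the Jacobian. In Section \ref{codes} we enlarge the group, and in Section \ref{products} we prove rigidity. Section \ref{final} contains the proof of Theorem \ref{main} and some applications.

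\section{Notations and Preliminaries}\label{pre}

Throughout, $p$ is an odd prime, $k=\overline{\F}_p$ and $m=p+1$. Thus $m=1$ in $k$, and $p=-1$ in $\zm$.

\subsection{The strata}\label{strata}
Let $C\to S$ be a smooth projective curve of genus $g\ge2$ over a $k$-scheme. Put $M=H^1_{\rm dR}(C/S)$, and let $E\subset M$ be the Hodge bundle. We recall some standard facts \cite{Oda,Katz}.

Frobenius and Verschiebung are linear maps $F:M^{(p)}\to M$ and $V:M\to M^{(p)}$, with $\ker V=\im F$ and $\im V=E^{(p)}$. Both $E$ and $\ker V$ are Lagrangian for the cup product. The restriction $V:E\to E^{(p)}$ is the Cartier operator. Over $k$, its kernel consists of the regular forms $d\varphi$ with $\varphi$ a rational function. We call these forms \emph{exact}; the dimension of the space of exact forms is the $a$-number.

If $S$ is smooth, the kernels of $V$ and of its iterates on $M$ are stable under the Gauss--Manin connection $\nabla$. For a vector field $\partial$ on $S$ and sections $\omega,\eta$ of $E$, we have
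\begin{equation}\label{KS}
\langle\nabla_\partial\omega,\eta\rangle=\pm\kappa(\partial)(\omega\eta).
\end{equation}
Here $\kappa(\partial)$ is the Kodaira--Spencer class, viewed as a functional on quadratic differentials.

The stratum $\mg^{(\alpha)}$ is the locally closed substack of $\mg$ that parametrizes families for which the cokernel of $V:E\to E^{(p)}$ is locally free of rank $\alpha$. For such a family, the kernel of $V|_E$ is a subbundle whose formation commutes with base change. Since $\ag^w$ is reduced and has constant $a$-number, say $\alpha$, we have $\mg^w\subseteq\mg^{(\alpha)}$ as substacks. The next lemma is well known.

\begin{lemma}\label{tangent}
Let $\xi\in H^1(C,T_C)$ be tangent to $\mg^{(\alpha)}$ at a curve $C/k$. Then $\xi(\omega\eta)=0$ for all exact forms $\omega,\eta$.
\end{lemma}
\begin{proof}
Consider the deformation over $k[\epsilon]/(\epsilon^2)$ defined by $\xi$. Its de Rham cohomology is canonically $M\otimes k[\epsilon]$, compatibly with $F$. So $\ker V=\im F$ is constant, whereas the Hodge bundle is the graph of $\pm\epsilon\xi$. The form $\omega$ lifts to an element $\omega+\epsilon\mu$ of the Hodge bundle killed by $V$. Then $\mu\in\ker V$, and $\xi(\omega\eta)=\pm\langle\mu,\eta\rangle=0$ because $\ker V$ is isotropic.
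\end{proof}

\subsection{The Hurwitz space}\label{hurwitz}
We describe a monodromy datum through its group of characters.

\begin{definition}
A \emph{code} is a subgroup $\TT\subseteq(\zm)^r$ which surjects onto each coordinate, and all of whose elements have coordinate sum zero.
\end{definition}

Let $\TT$ be a code with $r\ge3$, and put $G=\Hom(\TT,\mu_m)$. After a choice of generator of $\mu_m$, the $r$ coordinate functions give elements of $G$. They have order $m$, generate $G$ and have trivial product. So they form a monodromy datum $\gra$.

For distinct $x_1,\dots,x_r\in k$, let $y_j^m=x-x_j$, and write $y^c=\prod_j y_j^{c_j}$ for $c\in\Z^r$. The $G$-cover $C\to\Po$ branched at the $x_j$ has function field generated over $k(x)$ by the $y^c$ with $c \bmod m\in\TT$. It is unramified over $\infty$, and $y_j$ is a formal parameter at each point over $x_j$. Its genus is at least $2$.

These covers form a family over $H=\mathcal M_{0,r}$, and the resulting map $H\to\mgra$ is \'etale and surjective. Over a strictly henselian local base, the family has the form above in any coordinate for which the branch points are finite. Since $p\nmid\#G$, the completion of $H$ at a $k$-point is the fixed locus $\Def(C)^G$ in the universal deformation space of $C$; see \cite{BR}. On an invariant quadratic differential $R(x)\,dx^2$, the class $\kappa(\partial/\partial x_j)$ is a non-zero constant times the residue of $R$ at $x_j$.

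\begin{notation}
For $\tau\in(\zm)^r$ we identify each coordinate $\tau_j$ with its representative in $\{0,\dots,p\}$, and put $\wt\tau=\frac1m\sum_j\tau_j$. For $\tau\in\TT$, a subscript $\tau$ denotes the part of a representation on which $G$ acts as it does on $y^{-\tau}$. A vector is \emph{balanced} if its entries lie in $\{0,1,-1\}\subset\zm$, and $1$ and $-1$ occur equally often.
\end{notation}

Over $x_j$ we have $dx=y_j^p\,dy_j$. Hence, for $0\ne\tau\in\TT$,
\begin{equation}\label{forms}
E_\tau=\{P(x)\,y^{-\tau}dx:\ P\text{ a polynomial},\ \deg P\le\wt\tau-2\}.
\end{equation}
The signature is $f(\tau)=\dim E_\tau=\wt\tau-1$. The cup product puts $M_\tau$ and $M_{-\tau}$ in duality, and $V(M_\tau)=(E_{-\tau})^{(p)}$.

\subsection{The isotypic factors}\label{isotypic}
The Frobenius orbits in $\TT\setminus\{0\}$ are the sets $\OO=\{\tau,-\tau\}$. Accordingly, the $p$-divisible group of the Jacobian is a product $\prod_\OO J_\OO$ of principally quasi-polarized factors. As a $p$-divisible group, $J_\OO$ is also the corresponding factor for the cyclic cover $C/\ker\tau$. So, at a geometric point, it depends only on the branch points $x_j$ with $\tau_j\ne0$, up to the action of $\mathrm{PGL}_2$.

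Label $\OO$ so that $f(\tau)\le f(-\tau)$. We say that $J_\OO$ is \emph{$\mu$-ordinary} if $V^2:E_\tau\to(E_\tau)^{(p^2)}$ is bijective. This is an open condition. It agrees with the usual notion, but we need only the following fact.

\begin{lemma}\label{muord}
If $J_\OO$ is $\mu$-ordinary, then its Ekedahl--Oort type and its Newton polygon are determined by the signature.
\end{lemma}
\begin{proof}
If $\tau=-\tau$, then $J_\OO$ is ordinary. Otherwise its ordinary part has dimension $2f(\tau)$, and the Hodge space of its local-local part is concentrated in the character $-\tau$. Since $V$ exchanges $\tau$ and $-\tau$, it kills this Hodge space. So the local-local part is superspecial, of dimension $f(-\tau)-f(\tau)$.
\end{proof}

\section{Reduction to harmonic configurations}\label{harmonic}

Four distinct points $(a,b;c,d)$ of $\Po$ are \emph{harmonic} if their cross-ratio is $-1$. For finite points this means
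\begin{equation}\label{harm}
2(ab+cd)=(a+b)(c+d),
\end{equation}
and for $d=\infty$ it means $a+b=2c$. For a quadruple $q$ of distinct indices, let $D_q\subset\mathcal M_{0,r}$ be the locus where the corresponding points are harmonic. It is a fibre of the forgetful map to $\mathcal M_{0,4}$, and so it is a smooth irreducible divisor.

\begin{proposition}\label{mnev}
Let $X$ be a non-empty affine scheme of finite type over $k$. There exist $r_0\ge4$, quadruples $q_1,\dots,q_s$, and an open subscheme $Y$ of the scheme-theoretic intersection $\bigcap_iD_{q_i}\subseteq\mathcal M_{0,r_0}$, such that $Y$ is isomorphic to an open subscheme of some $X\times\A^{N_0}$ that surjects onto $X$.
\end{proposition}
\begin{proof}
The scheme $X$ has a model $X_0$ over a finite field, and is open and closed in $X_0\otimes_{\F_p}k$. So we may assume that $X$ is defined over $\F_p$. After adding variables, we may assume that $X\subseteq\A^n$, with $n\geq 1$, is cut out by polynomials over $\F_p$ of degree at most $2$.

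We place three of the marked points at $0,1,\infty$, and regard the positions of the others as unknowns. It suffices to find harmonic conditions such that:
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item as polynomial equations in the unknowns, they define a scheme isomorphic to $X\times\A^{N_0}$;
\item on the fibre over each point of $X(k)$, the unknowns and the constants $0,1$ are pairwise distinct functions.
\end{enumerate}
Indeed, we then take for $Y$ the open subscheme on which all the marked points are distinct.

\emph{Step 1.} We first achieve (a) and (b) while also allowing linear equations. Let $\widetilde X\subseteq\A^{5n}$ be the preimage of $X$ under the map $(z_{ij})\mapsto(z_{i1}+\dots+z_{i5})_i$. Then $\widetilde X\cong X\times\A^{4n}$. Let $\ell$ run through the variables $z_{ij}$ and the sums of two distinct variables. For each $\ell$, introduce unknowns $[\ell]$, $[-\ell]$, $[\ell^2]$, and require
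\[([\ell],[-\ell];0,\infty)\qquad\text{and}\qquad(1,[\ell^2];[\ell],[-\ell])\]
to be harmonic. These conditions say that $[-\ell]=-[\ell]$ and $[\ell^2]=[\ell]^2$.

Impose also $[z+z']=[z]+[z']$ for distinct variables $z,z'$. Since $2zz'=(z+z')^2-z^2-z'^2$, the equations of $\widetilde X$ can be written as $\F_p$-linear relations among $1$, the $[\ell]$ and the $[\ell^2]$. Impose these as well. The resulting scheme is $\widetilde X$.

A fibre of $\widetilde X\to X$ is a translate of the linear space $\{\sum_jz_{ij}=0\text{ for all }i\}$. No non-zero linear form in at most four variables vanishes on that space. So, on the fibre, the functions $\pm\ell$ have distinct non-zero linear parts, and the $\ell^2$ have distinct non-zero quadratic parts. This gives (b).

\emph{Step 2.} We now remove the linear equations one at a time. Repeating terms as needed, such an equation reads $a_1+\dots+a_e=0$, where each $a_i$ is $1$ or an unknown from Step 1. Introduce new unknowns $v_1,\dots,v_e$ and, as above, their negatives. Put
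\[(s_1,\dots,s_{3e})=(a_1,v_1,a_2,v_2,\dots,a_e,v_e,-v_1,\dots,-v_e).\]
Introduce further unknowns $b_i,h_i$ for $i\in\Z/3e$, and replace the linear equation by the harmonic conditions
\[b_{i-1}+s_i=2h_i,\qquad b_i+0=2h_i\qquad(i\in\Z/3e).\]
These express the new unknowns in terms of the old ones and of the free parameters $b_0,v_1,\dots,v_e$. They impose exactly one further equation, $\sum s_i=0$, which is the one we removed. So (a) is preserved.

We check (b). Each new unknown involves a new parameter, and so differs from the old ones. The coefficient of $b_0$ is $0$ in $\pm v_i$, $1$ in $b_i$ and $\frac12$ in $h_i=b_i/2$. So it remains to show that $b_j-b_i=s_{i+1}+\dots+s_j$ is non-zero for $0\le i<j<3e$. Suppose that this sum is independent of $v_1,\dots,v_e$. It does not contain the term $s_{3e}=-v_e$, so it cannot contain $s_{2e}=v_e$. Hence it lies on one side of $s_{2e}$, where no $v$ can cancel. It therefore consists of a single term $a_l$, which is non-zero on the fibre by (b).
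\end{proof}

\section{The $p$-kernel of an isotypic factor}\label{factors}

Fix a code $\TT\subseteq(\zm)^r$. In this section we find characters that recognize a harmonic quadruple, and we give a criterion for a character to impose no condition at all.

\subsection{Detecting a harmonic quadruple}

\begin{definition}
A character $\tau\in\TT$ \emph{detects} a quadruple $q$ if its coordinates on $q$ are $(2,2;p-1,p-1)$ and its remaining coordinates form a balanced vector.
\end{definition}

\begin{lemma}\label{detect}
Suppose that $\tau$ detects $q$. Let $R$ be a local Artinian $k$-algebra with residue field $k$, and consider the cover given by a point of $H(R)$. This point lies in $D_q(R)$ if and only if $E_\tau$ contains a form which is killed by $V$ and is non-zero on the closed fibre.

Moreover, at a point of $H(k)$ the factor $J_{\{\tau,-\tau\}}$ is ordinary if and only if the point does not lie on $D_q$.
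\end{lemma}
\begin{proof}
We may assume $q=(1,2;3,4)$. Let $I=\{j>4:\tau_j=1\}$. Then $\wt\tau=2+\#I$, so the forms in $E_\tau$ are the $\omega=Py^{-\tau}dx$ with $\deg P\le\#I$.

Let $e\in\Z^r$ be $(-2,-2,1,1)$ on $q$, equal to $-1$ on $I$, and zero elsewhere. Then $-\tau=me+pc$ for a vector $c\in\Z^r$ with $c\equiv\tau\pmod m$. Hence $\omega=(y^c)^p\rho$, where $y^c$ is a function on $C$ and
\[\rho=\frac{(x-x_3)(x-x_4)\,P(x)\,dx}{(x-x_1)^2(x-x_2)^2\prod_{j\in I}(x-x_j)}.\]
Away from the $x_j$ and $\infty$, the cover is \'etale and $y^c$ is a unit. So $V\omega=0$ if and only if the Cartier operator kills $\rho$.

Now $\rho$ is a combination of forms $dx/(x-x_j)^2$ and $dx/(x-x_j)$. The Cartier operator kills the former and sends the latter to linearly independent forms. So $V\omega=0$ if and only if all residues of $\rho$ vanish. The residues at the points of $I$ vanish exactly when $P=\lambda\prod_{j\in I}(x-x_j)$ with $\lambda\in R$. The residues at $x_1$ and $x_2$ are then
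\[\pm\lambda\,\frac{(x_1+x_2)(x_3+x_4)-2(x_1x_2+x_3x_4)}{(x_1-x_2)^3}.\]
The form $\omega$ is non-zero on the closed fibre exactly when $\lambda$ is a unit. By \eqref{harm}, this proves the first assertion.

The character $-\tau$ detects $(3,4;1,2)$, which defines the same divisor. So, over $k$, the Cartier operator is injective on both $E_\tau$ and $E_{-\tau}$ if and only if the point is not on $D_q$.
\end{proof}

\subsection{A criterion of $\mu$-ordinariness}
Fix $r_0\le r$ and arbitrary distinct points $x_1,\dots,x_{r_0}\in k$. Let the $x_j$ with $j>r_0$ be independent variables. We consider the cover over a separable closure $K$ of the field that they generate over $k$.

\begin{definition}
A character $\tau\in\TT$ is \emph{visible} if $\tau_j\notin\{0,1,p\}$ for at least $r_0$ indices $j>r_0$.
\end{definition}

If $\tau$ is visible, so is $-\tau$.

\begin{proposition}\label{transverse}
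Let $\tau\neq0$ be visible, and let $W\subseteq M_\tau$ be a $K$-subspace stable under $\nabla$. Then $W\cap E_\tau=0$ or $W+E_\tau=M_\tau$.
\end{proposition}
\begin{proof}
Suppose not. Then $W\cap E_\tau$ and $W^\perp\cap E_{-\tau}$ are both non-zero. By \eqref{forms} we identify them with spaces of polynomials $\mathcal P$ and $\mathcal P'$. Let $r_\tau$ be the number of non-zero coordinates of $\tau$. If $\omega,\eta$ correspond to $P\in\mathcal P$ and $P'\in\mathcal P'$, then
\begin{equation}\label{degree}
\omega\eta=\frac{PP'\,dx^2}{\prod_{\tau_j\ne0}(x-x_j)},\qquad\deg PP'\le\wt\tau+\wt{-\tau}-4=r_\tau-4.
\end{equation}

Let $j>r_0$ with $\tau_j\ne0$, and write $\nabla_j=\nabla_{\partial/\partial x_j}$. Let $b_j$ and $b'_j$ be the least orders of vanishing at $x_j$ of elements of $\mathcal P$ and $\mathcal P'$. As $\nabla_j\omega\in W$, we have $\langle\nabla_j\omega,\eta\rangle=0$. By \eqref{KS} this gives $P(x_j)P'(x_j)=0$ for all $P,P'$. So $b_j+b'_j\ge1$.

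We claim that if $b_j\ge1$, then $b_j\equiv\tau_j\pmod p$. Extend $\partial/\partial x_j$ to the derivation $\partial_j$ of the function field of $C$ with $\partial_jx=0$. It is regular away from the fibre over $x_j$. Near that fibre the lift $\partial_j+\partial/\partial x$ is regular, since it kills $x-x_j$. The class $\nabla_j\omega$ is represented by the \v Cech cocycle made of the Lie derivatives of $\omega$ along these two lifts and of the contraction of $\omega$ with their difference. That contraction is $Py^{-\tau}$, which is regular along the fibre because $P(x_j)=0$. So the cocycle is cohomologous to the regular form
\[\partial_j\omega=\Big(\partial_jP+\frac{\tau_jP}{x-x_j}\Big)y^{-\tau}dx.\]
This form therefore lies in $W\cap E_\tau$. Choose $P=(x-x_j)^{b_j}P_1$ with $P_1(x_j)\ne0$. Then the coefficient of $(x-x_j)^{b_j-1}$ in the bracket is $(\tau_j-b_j)P_1(x_j)$. It vanishes by the minimality of $b_j$, which proves the claim.

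The space $W^\perp$ is also stable under $\nabla$. So $b_j'\ge1$ likewise implies $b'_j\equiv m-\tau_j\pmod p$. Hence, if $\tau_j\notin\{1,p\}$, neither $b_j$ nor $b_j'$ equals $1$, and $b_j+b_j'\ge2$. Summing over $j$, we get
\[\deg PP'\ge(r_\tau-r_0)+r_0=r_\tau\]
for non-zero $P,P'$. This contradicts \eqref{degree}.
\end{proof}

\begin{corollary}\label{visible}
If $\tau\neq0$ is visible, then $J_{\{\tau,-\tau\}}$ is $\mu$-ordinary over $K$.
\end{corollary}
\begin{proof}
We may assume $f(\tau)\le f(-\tau)$. Apply Proposition \ref{transverse} to $\ker V\cap M_{-\tau}$. It shows that $V:E_{-\tau}\to(E_\tau)^{(p)}$ is injective or surjective, and hence surjective. Therefore $V^2(M_\tau)=(E_\tau)^{(p^2)}$. Now apply the proposition to $\ker V^2\cap M_\tau$. It shows that $V^2:E_\tau\to(E_\tau)^{(p^2)}$ is injective or surjective, and hence bijective.
\end{proof}

\section{Enlarging the monodromy datum}\label{codes}

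For rigidity we need a code in which every non-zero character is highly ramified, but which has so many characters that their coordinates can be prescribed almost freely. We obtain one by a probabilistic argument of Gilbert--Varshamov type.

\begin{proposition}\label{code}
Let $B$ be a set of $b\ge0$ indices, and let $\TT_0\subseteq(\zm)^B$ be a code. Let $T$ be a set of $t$ further indices, with $t$ even and sufficiently large. Put $\mathcal V=\TT_0\times(\zm)^T$. There is a code $\TT\subseteq\mathcal V$ with the following properties.
\begin{enumerate}[leftmargin=*]
\item Every non-zero $\theta\in\TT$ satisfies $\wt\theta\ge20(b+2)$.
\item Let $v\in\mathcal V$ have coordinate sum zero, and let $Z\subset T$ with $\#Z\le t/16$. Then $v+\varepsilon\in\TT$ for some balanced vector $\varepsilon$ supported on $T\setminus Z$.
\item For every $j\in B\sqcup T$ there is a set $\Sigma_j\subset T\setminus\{j\}$, with $b+1+\#\Sigma_j\le t/(400m)$, such that every $v\in\mathcal V$ agrees outside $\Sigma_j$ with an element of $\TT$.
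\end{enumerate}
\end{proposition}
\begin{proof}
Let $n=\lfloor\sqrt t\rfloor$. Choose $h_l\in(\zm)^n$, for $l\in B\sqcup T$, independently and uniformly at random. Put
\[\TT=\Big\{v\in\mathcal V:\ \sum_lv_l=0,\ \sum_lv_lh_l=0\Big\}.\]
We show that (1)--(3) hold with probability tending to $1$ as $t\to\infty$. Property (3) implies that $\TT$ surjects onto each coordinate, so that $\TT$ is a code.

A vector $v$ with $\wt v<20(b+2)$ has fewer than $d=20m(b+2)$ non-zero coordinates. There are at most $(m(b+t))^d$ such vectors. A given non-zero vector lies in $\TT$ with probability at most $2^{-n}$. Since $d$ does not depend on $t$, this gives (1).

Partition $T$ into $t/2$ ordered pairs, and for a pair $\pi=(l,l')$ put $\delta_\pi=h_l-h_{l'}$. The $\delta_\pi$ are independent and uniform. For a non-trivial complex character $\psi$ of $(\zm)^n$, each event $\psi(\delta_\pi)\ne1$ has probability at least $1/2$. By Hoeffding's inequality, the probability that fewer than $t/8$ of these events occur is at most $e^{-t/16}$. Since $m^ne^{-t/16}\to0$, we may assume that at least $t/8$ of them occur for every $\psi\neq1$.

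Given $Z$, discard the pairs that meet it. Let $\delta$ be the sum of the $\delta_\pi$ over a uniformly random subset of the remaining pairs. Let $\beta<1$ be the maximum of $|1+\zeta|/2$ over the complex $m$-th roots of unity $\zeta\neq1$. For $\psi\neq1$ and large $t$, the expectation of $\psi(\delta)$ has absolute value
\[\prod_\pi\frac{|1+\psi(\delta_\pi)|}2\le\beta^{t/16}<m^{-n}.\]
By Fourier inversion, $\delta$ takes every value. Choose a subset for which $\delta=-\sum v_lh_l$, and let $\varepsilon$ be $(1,-1)$ on each of its pairs and zero elsewhere. This gives (2).

In particular, the $\delta_\pi$ with $j\notin\pi$ generate $(\zm)^n$. A minimal generating subset has at most $n\log_2m$ elements. Let $\Sigma_j$ be the union of the corresponding pairs; it satisfies the stated bound for large $t$. Given $v$, first change one coordinate in $\Sigma_j$ to make the coordinate sum zero. Then add multiples of $(1,-1)$ on these pairs to make $\sum v_lh_l$ zero. This gives (3).
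\end{proof}

\section{Products of exact differentials}\label{products}

In this section $\TT$ is a code as in Proposition \ref{code}, with $r=b+t$, and $C/k$ is a cover with this datum. The positions of the branch points are arbitrary.

\begin{theorem}\label{span}
For every non-zero $\theta\in\TT$, the space $H^0(C,\Omega_C^{\otimes2})_\theta$ is spanned by products of two exact forms.
\end{theorem}

Fix $\theta\neq0$, and put $n=\wt\theta$; note that $n\geq40$. For $R\in k(x)$, the quadratic differential $R\,y^{-\theta}dx^2$ has order $m\operatorname{ord}_{x_j}R-\theta_j+2p$ over $x_j$. It is regular over $\infty$ if and only if $\deg R\le n-4$. So $H^0(C,\Omega_C^{\otimes2})_\theta$ is identified with
\begin{equation}\label{L}
L=k[x]_{\le n-4}\ \oplus\bigoplus_{j:\ \theta_j\ne p}k\cdot\frac1{x-x_j}.
\end{equation}

\begin{definition}
An integer is \emph{admissible} if it lies in $\{-p\}\cup\{0,\dots,p\}$. A \emph{splitting} of $\theta$ is a pair $c,c'\in\Z^r$ with admissible entries and with reductions in $\TT$, such that
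\[c+c'+\theta=me\qquad\text{for some }e\in\{0,1,2\}^r.\]
An index $l$ is \emph{standard} for the splitting if $\{c_l,c'_l\}=\{-p,\,p-\theta_l\}$, or if $c_l=c_l'=\theta_l=0$. In both cases $e_l=0$. To a splitting we attach the integers $N,N'$ and the polynomial $W$ given by
\[N=-\frac1m\sum_lc_l,\qquad N'=-\frac1m\sum_lc'_l,\qquad W=\prod_l(x-x_l)^{e_l}.\]
They satisfy $N+N'=n-\deg W$.
\end{definition}

\begin{lemma}\label{splitting}
For every index $j$ there is a set of indices $\Sigma\ni j$, with $20\,\#\Sigma\le n$, which has the following property. For each pair of admissible integers $(\gamma,\gamma')$ with $\gamma+\gamma'+\theta_j\in\{0,m\}$, one can choose a splitting with $(c_j,c_j')=(\gamma,\gamma')$, in such a way that:
\begin{enumerate}[leftmargin=*]
\item every $l\notin\Sigma$ is standard;
\item for $l\notin\Sigma$ with $\theta_l\ne0$, the pair $(c_l,c'_l)$ does not depend on $(\gamma,\gamma')$;
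\item $N,N'\ge7\,\#\Sigma$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $S=\{l\in T:\theta_l\ne0\}$. The choice of $\Sigma$ depends on the size of $S$.

\noindent\textbf{Case 1}: $\#S\le t/16-2$. Choose $j_1\in T\setminus\{j\}$ and put $\Sigma=B\cup\{j,j_1\}$. Then $20\,\#\Sigma\le n$ by Proposition \ref{code}(1).

\noindent\textbf{Case 2}: $\#S>t/16-2$. Put $\Sigma=B\cup\{j\}\cup\Sigma_j$. The bound in Proposition \ref{code}(3) forces $t\ge160$, so $\#S\ge t/20$. Hence $n\ge t/(20m)\ge20\,\#\Sigma$.

In both cases, choose standard entries on $S\setminus\Sigma$ once and for all. At each such index $c_l-c'_l=\pm(2p-\theta_l)$, and the sign is at our disposal. Choosing the signs successively, we can arrange that
\[\Big|\sum_{l\in S\setminus\Sigma}(c_l-c'_l)\Big|\le2p.\]

Given $(\gamma,\gamma')$, pick $v\in\mathcal V$ with $v_j\equiv\gamma$, with $v_l\equiv c_l$ on $S\setminus\Sigma$, and with $v_l=0$ on $T\setminus(S\cup\Sigma)$. In Case 1, adjust $v_{j_1}$ to make the coordinate sum zero, and apply Proposition \ref{code}(2) with $Z=(S\cup\Sigma)\cap T$. In Case 2, apply Proposition \ref{code}(3). Either way we obtain $\tau\in\TT$ which agrees with $v$ at $j$ and on $S\setminus\Sigma$, and which is balanced on $T\setminus(S\cup\Sigma)$.

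On the latter set, put $(c_l,c'_l)=(0,0)$, $(-p,p)$ or $(p,-p)$, according as $\tau_l$ is $0$, $1$ or $-1$. These indices contribute $0$ in total to $\sum(c_l-c'_l)$. On $\Sigma\setminus\{j\}$, let $c_l,c'_l\in\{0,\dots,p\}$ represent $\tau_l$ and $-\theta_l-\tau_l$. Then $c\equiv\tau$ and $c'\equiv-\theta-\tau$ modulo $m$, so $(c,c')$ is a splitting satisfying (1) and (2).

Finally, with $\sigma=\#\Sigma$, we have $N+N'\ge n-2\sigma\geq18\sigma$ and $|N-N'|\le2\sigma+2$. This gives (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{span}]
Let $Q\subseteq L$ be the subspace spanned by products of two exact forms.

Consider a splitting given by Lemma \ref{splitting}, and a polynomial $P$ of degree at most $N$. We claim that $d(Py^c)$ is regular. The function $Py^c$ is regular over $\infty$, and can have poles only over the $x_l$ with $c_l=-p$. There it equals $y_l^{-p}\varphi$ for a power series $\varphi$ in $x-x_l$. Its differential is $y_l^{-p}\dot\varphi\,dx=\dot\varphi\,dy_l$, where the dot denotes $d/dx$. This proves the claim.

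We have $d(Py^c)=(\dot P+AP)y^cdx$, with $A=\sum_lc_l/(x-x_l)$. Define $A'$ from $c'$ in the same way. Then
\[\Phi(P_1,P_2):=W\,(\dot P_1+AP_1)(\dot P_2+A'P_2)\in Q\]
whenever $\deg P_1\le N$ and $\deg P_2\le N'$. A direct computation gives
\begin{align*}
\Phi(x^2P_1,P_2)-2\Phi(xP_1,xP_2)+\Phi(P_1,x^2P_2)&=-2WP_1P_2,\\
\Phi(xP_1,P_2)-\Phi(P_1,xP_2)&=W(P_1\dot P_2-\dot P_1P_2)+(A'-A)WP_1P_2.
\end{align*}
Take $\deg P_1\le N-2$ and $\deg P_2\le N'-2$. The products $P_1P_2$ span the polynomials of degree at most $n-4-\deg W$. As $p$ is odd, we conclude that
\begin{equation}\label{star}
R\in Q\ \text{ and }\ (A'-A)R\in Q\qquad\text{for every multiple $R$ of $W$ with }\deg R\le n-4.
\end{equation}
We now obtain the summands of \eqref{L} in three steps.

\emph{Step 1: polynomials.} For each $j$, take the splitting with $(\gamma,\gamma')=(-p,p-\theta_j)$. Its polynomial $W_j$ has degree at most $n/10$ and does not vanish at $x_j$. So the $W_j$ have no common root. Let $W$ be one of them, and let $\widetilde W$ be a $k$-linear combination of them that is prime to $W$. Any polynomial $R$ of degree at most $n-4$ can be written as $R=P_1\widetilde W+P_2W$ with $\deg P_1<\deg W$. The first summand is a sum of multiples of the $W_j$ of degree at most $n/5\le n-4$. Hence the second summand also has degree at most $n-4$. By \eqref{star}, $R\in Q$.

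\emph{Step 2: poles with $1\le\theta_j\le p-1$.} Take the two splittings at $j$ with $(\gamma,\gamma')$ equal to $(-p,p-\theta_j)$ and to $(p-\theta_j,-p)$. They share the set $\Sigma$. Let $\Delta$ be the difference of their two functions $A'-A$.

If $l\notin\Sigma$ and $\theta_l\ne0$, the two splittings agree at $l$. If $l\notin\Sigma$ and $\theta_l=0$, all their entries at $l$ are divisible by $p$. So $\Delta$ has poles only at indices in $\Sigma$. Its residue at $x_j$ is $-2\theta_j\ne0$.

The polynomial $R=\prod_{l\in\Sigma\setminus\{j\}}(x-x_l)^2$ is a multiple of $W$ for both splittings, and has degree at most $n/10$. So $\Delta R\in Q$ by \eqref{star}. Its only finite pole is a simple pole at $x_j$. By Step 1, $1/(x-x_j)\in Q$.

\emph{Step 3: poles with $\theta_j=0$.} Take the splitting at $j$ with $(\gamma,\gamma')=(2,p-1)$, and put $P=\prod_{l\in\Sigma\setminus\{j\}}(x-x_l)$. Then $\Phi(P,P)\in Q$ by Lemma \ref{splitting}(3). At $x_j$, the polynomial $W$ has a simple zero, while $A$ and $A'$ have simple poles. So $\Phi(P,P)$ has a simple pole there. It has no pole at the other indices of $\Sigma$, and none at an index $l\notin\Sigma$ with $\theta_l=0$. Since it lies in $L$, its remaining poles are covered by Step 2. Hence $1/(x-x_j)\in Q$.
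\end{proof}

\begin{corollary}\label{etale}
Let $\alpha$ be the $a$-number of $C$. The action of $G$ extends to the universal deformation of $C$ in $\mg^{(\alpha)}$. Consequently, for all $\alpha$ and $w$, the morphisms
\[H\times_{\mg}\mg^{(\alpha)}\to\mg^{(\alpha)}\qquad\text{and}\qquad H\times_{\mg}\mg^w\to\mg^w\]
are \'etale.
\end{corollary}
\begin{proof}
The stratum $\mg^{(\alpha)}$ cuts out a $G$-stable closed formal subscheme $\operatorname{Spf}R$ of $\Def(C)$. By Lemma \ref{tangent} and Theorem \ref{span}, $G$ acts trivially on the cotangent space of $R$. As $p\nmid\#G$, a basis of that space lifts to $G$-invariant elements, and these generate $R$ topologically. So $G$ acts trivially on $R$. This means that $\operatorname{Spf}R\subseteq\Def(C)^G$, which is the completion of $H$. Hence the first morphism is an isomorphism on completed local rings. The second is a base change of the first.
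\end{proof}

Taking $B=\emptyset$ proves the first part of Theorem \ref{rigid}. The last part follows because the data in the next section also come from Proposition \ref{code}.

\section{Main result}\label{final}

Let $X$ be as in Theorem \ref{main}, and let $r_0$, $q_1,\dots,q_s$ and $Y$ be given by Proposition \ref{mnev}. We begin by choosing the monodromy datum.

For $i\le s$, let $\rho_i\in(\zm)^{r_0}$ be $(2,2;-2,-2)$ on $q_i$ and zero elsewhere. Let $\rho_{s+1},\dots,\rho_{s'}$ be the differences of two distinct standard basis vectors. To $\lambda\in(\zm)^{s'}$ we attach the vector whose first $r_0$ coordinates are $\sum_i\lambda_i\rho_i$, and whose further coordinates are $r_0$ copies of each of
\[\pm\lambda_i\quad(1\le i\le s'),\qquad\pm\lambda_i\pm\lambda_{i'}\quad(1\le i<i'\le s'),\]
with all choices of sign. This vector determines $\lambda$. As $\lambda$ varies, these vectors form a code $\TT_0$.

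Let $\TT\subseteq(\zm)^r$ be obtained from $\TT_0$ by Proposition \ref{code}, and let $\gra$ be its monodromy datum. For $\tau\in\TT$, write $\lambda(\tau)$ for the parameter of its component in $\TT_0$.

\begin{lemma}\label{datum}
Each $q_i$ is detected by an element of $\TT$. If $\lambda(\tau)$ has at least two non-zero entries, then $\tau$ is visible.
\end{lemma}
\begin{proof}
Let $\lambda$ be the $i$-th basis vector, with $i\le s$. The corresponding element of $\TT_0$ is $\rho_i$ followed by a balanced vector. Extend it by zero, and apply Proposition \ref{code}(2) with $Z=\emptyset$. The result detects $q_i$.

Now suppose that $\lambda_i,\lambda_{i'}\ne0$ with $i<i'$. If both lie in $\{1,-1\}$, then one of the sums $\pm\lambda_i\pm\lambda_{i'}$ equals $2$, which is not in $\{0,1,-1\}$ since $m\ge4$. So in every case one of the repeated coordinates lies outside $\{0,1,-1\}$, and it occurs $r_0$ times.
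\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Write $D_i$ for the divisor $D_{q_i}$ in $H=\mathcal M_{0,r}$. Let $\widetilde Y\subseteq H$ be the preimage of $Y$ under the forgetful map. It is open in $\bigcap_iD_i$, and it is isomorphic to an open subscheme of $X\times\A^N$, with $N=N_0+r-r_0$. For $z\in Y(k)$, let $\eta_z$ be the generic point of the fibre of $\widetilde Y$ over $z$.

\emph{Step 1: the choice of $U$.} For each orbit $\OO=\{\tau,-\tau\}$ we choose $Z_\OO\in\{H,D_1,\dots,D_s\}$ such that, for every $z$, the factor $J_\OO$ has the same Ekedahl--Oort type and Newton polygon at $\eta_z$ as at the generic point of $Z_\OO$.

Suppose that $\lambda(\tau)$ has at least two non-zero entries. Take $Z_\OO=H$. By Lemma \ref{datum} and Corollary \ref{visible}, $J_\OO$ is $\mu$-ordinary at $\eta_z$, and hence also at the generic point of $H$. So Lemma \ref{muord} applies.

Suppose that $\lambda(\tau)$ has exactly one non-zero entry, in a position $i\le s$. Take $Z_\OO=D_i$, and let $I$ consist of the indices in $q_i$ and all $j>r_0$. In the remaining cases take $Z_\OO=H$, and let $I$ consist of all $j>r_0$ and three indices $j\le r_0$, including the at most two with $\tau_j\ne0$. In these situations $\tau$ is supported on $I$, so $J_\OO$ depends only on the image of the point in $\mathcal M_{0,I}$. Now $\eta_z$ and the generic point of $Z_\OO$ have the same image there. It is the generic point of the harmonic divisor if $Z_\OO=D_i$, and that of $\mathcal M_{0,I}$ if $Z_\OO=H$. So $Z_\OO$ has the required property.

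Let $Z_\OO^\circ\subseteq Z_\OO$ be the open subscheme on which both invariants of $J_\OO$ take their generic values, and put
\[U=\widetilde Y\cap\bigcap_\OO Z_\OO^\circ.\]
Since $\widetilde Y\subseteq Z_\OO$ for all $\OO$, the scheme $U$ is open in $\widetilde Y$. It contains every $\eta_z$, so it surjects onto $X$. The Ekedahl--Oort type $w$ and the Newton polygon of the Jacobian are constant on the points of $U$. Let $\alpha$ be the $a$-number of $w$.

\emph{Step 2: proof of (1).} Let $H^w\subseteq H^{(\alpha)}$ be the preimages in $H$ of $\mg^w$ and $\mg^{(\alpha)}$. By Corollary \ref{etale}, it suffices to show that $U$ is an open subscheme of both. Fix $u\in U(k)$, and denote completions at $u$ by a hat. Then $\widehat U=\bigcap_i\widehat D_i$, and it suffices to prove that
\[\widehat U\subseteq\widehat H^w\qquad\text{and}\qquad\widehat H^{(\alpha)}\subseteq\bigcap_i\widehat D_i.\]

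Since $U$ may be non-reduced, the first inclusion needs an argument. Let $\Lambda$ be the completed local ring of the smooth scheme $\prod_\OO Z_\OO^\circ$ at $(u,\dots,u)$. Pull back $J_\OO$ along the $\OO$-th projection, and take the product over all $\OO$. This is a principally quasi-polarized deformation over $\Lambda$ of the $p$-divisible group of the Jacobian at $u$. By the Serre--Tate theorem \cite{KatzST} and Grothendieck's existence theorem, it comes from a principally polarized abelian scheme over $\Lambda$. All geometric fibres of this abelian scheme have type $w$, and $\Lambda$ is reduced. So the classifying map $\Spec\Lambda\to\ag$ factors through $\ag^w$. By Serre--Tate again, its restriction along the diagonal map from $\widehat U$ is the Torelli map. Hence $\widehat U\subseteq\widehat H^w$.

For the second inclusion, let $R$ be an Artinian quotient of the local ring of $H^{(\alpha)}$ at $u$, and let $\tau$ detect $q_i$. As $u\in D_i$, Lemma \ref{detect} gives a non-zero exact form in $E_\tau$ at $u$. Over $R$, the kernel of $V|_E$ is a $G$-stable subbundle compatible with base change. So this form lifts to a form in $E_\tau$ over $R$ that is killed by $V$. By Lemma \ref{detect} again, $\Spec R\subseteq D_i$. This proves (1).

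\emph{Step 3: proof of (2).} The set $U$ lies in one Newton stratum of $H$, which lies in one $p$-rank stratum. Near $u$, the $p$-rank of each $J_\OO$ is at least its value at $u$. So, on the $p$-rank stratum near $u$, every $J_\OO$ has the same $p$-rank as at $u$. In particular the factors that detect the $q_i$ remain non-ordinary. By Lemma \ref{detect}, near $u$ the $p$-rank stratum is set-theoretically contained in $\bigcap_iD_i$, and hence in $U$. So $U_{\rm red}$ is open in both reduced strata. Since $H\to\mgra$ is \'etale, (2) follows.
\end{proof}

As $U\to X$ is smooth and surjective, Corollary \ref{murphy} follows at once.

\begin{remark}\label{examples}
For $X=\Spec k[z]/(z^e)$ we obtain an irreducible component of some $\mg^w$ of multiplicity exactly $e$. Other choices give strata with embedded components, and strata that are not normal or not Cohen--Macaulay. Let $X$ be the union of a line and a linear space of dimension $d+1$ that meet in a point. We then obtain two irreducible components of one stratum which meet, and whose dimensions differ by $d$. This example applies to the Ekedahl--Oort and $a$-number strata of $\mg$, and to the Newton and $p$-rank strata of $\mgra$. Hence the purity theorems of \cite{FvdG} and \cite{GP} do not extend to Hurwitz spaces of abelian covers.
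\end{remark}

\begin{remark}
Theorem \ref{rigid} identifies components of strata of $\mg$ at both ends of the stratification of $\mgra$. At one end, by Corollary \ref{etale}, the open stratum of $\mgra$ is dense in an irreducible component of an Ekedahl--Oort stratum of $\mg$, and this component is generically reduced.

At the other end, let $\F\subset k$ be a large finite field. Take $B=\emptyset$ and $T=\Po(\F)$ in Proposition \ref{code}, and let $C$ be the cover branched at the points of $\Po(\F)$. By Proposition \ref{code}(2), every quadruple is detected by some character. Consider a deformation of $C$ in its $a$-number stratum, over a local Artinian $k$-algebra $R$ with residue field $k$. By Corollary \ref{etale} it is a $G$-cover. Write its branch points as $\varphi(a)$ for $a\in\Po(\F)$, normalized so that $\varphi$ fixes $0,1,\infty$. By Lemma \ref{detect}, $\varphi$ preserves harmonic quadruples. So it preserves midpoints and squares, and restricts to a ring homomorphism $\F\to R$. The only such lift of $\F\subset k$ is the constant one. Thus $C$ is an isolated reduced point of its $a$-number stratum in $\mg$, and hence of its Ekedahl--Oort stratum.
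\end{remark}

\begin{remark}\label{limits}
The assumption that $p$ is odd is essential to the method. In characteristic $2$ the product of two exact forms is a square times $dx^2$, so Theorem \ref{span} cannot hold there. The method also does not reach the Newton strata of $\mg$. The $a$-number can drop in a family with constant Newton polygon, so Lemma \ref{tangent} does not apply to such a family. We do not know whether the Newton strata of $\mg$ satisfy Murphy's law.
\end{remark}

\end{document}
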